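# Exact and Noise-Tolerant Decomposition of Tensors of Low Partition Rank in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how to write a tensor of fixed order $k$ as a short sum of products of lower-order tensors. The least number $r$ of such products over $\mathbb C$, the partition rank, is NP-hard to compute. We give a randomized polynomial-time algorithm that decomposes any rational tensor exactly, over $\mathbb Q$, into at most $(2^{k-1}-1)r$ products. A second algorithm tolerates arbitrary noise. If the input lies within distance $\delta$ of partition rank $r$, it returns $O_k(r)$ products, with an error at most $\delta$ times a polynomial in the dimension and the logarithm of the signal-to-noise ratio. The rank may grow with the dimension, and no genericity or conditioning assumption is made. Both results extend to strength decompositions of polynomials.

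**Keywords:** Partition Rank, Strength, Tensor Decomposition, Lattice Reduction, Spectral Factorization

## 1 Introduction

Many problems involve a multilinear form or a polynomial that is built from a few pieces of lower degree. The strength of Schmidt (1985) and the partition rank of Naslund (2020) count these pieces. They are used in the circle method, in the proof of Stillman's conjecture by Ananyan and Hochster (2020), in circuit lower bounds (Brand et al., 2026), and in measuring entanglement (Denker et al., 2026).

The existence of short decompositions is now well understood. Cohen and Moshkovitz (2023) bound the partition rank over an algebraically closed field by $2^{k-1}-1$ times the geometric rank. Baily and Lampert (2024) obtain a linear bound over number fields. Chen and Ye (2026a,b) treat infinite fields and prove the linear bound by the analytic rank over every finite field.

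Much less is known about finding a decomposition. Minimizing the number of terms is NP-hard already for $k=3$ (Bläser et al., 2021), and the available methods cover restricted cases.

- Tensor scaling (Bürgisser et al., 2018) and the $G$-stable rank (Derksen, 2022) detect terms that have a linear factor. For $k=3$, with linear factors confined to two modes, an optimal decomposition can be computed (Ivanyos et al., 2018; Franks et al., 2023).
- Bhattacharyya (2014) handles a constant number of terms over a fixed prime field.
- Garg et al. (2020) and Bafna et al. (2022) recover sums of powers under non-degeneracy conditions. Shpilka and Tal (2026) remove such conditions when the exponent is large relative to the number of terms.
- Denker et al. (2026) search for partition rank decompositions by local optimization.

For $k\ge4$, neither factor of a term need be linear, and unfolding the tensor into a matrix can hide the structure. For example,
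$$\langle z_1,z_2\rangle\langle z_3,z_4\rangle+\langle z_1,z_3\rangle\langle z_2,z_4\rangle+\langle z_1,z_4\rangle\langle z_2,z_3\rangle,\qquad z_i\in\mathbb C^n,$$
has three terms, but each of its unfoldings has rank $n$ or $n(n+1)/2$. To our knowledge, for $k\geq4$ no polynomial-time algorithm was known that finds $O_k(r)$ terms for every tensor of partition rank $r$, with or without noise.

This paper gives such algorithms. We restrict the first argument to a large subspace, substitute a random vector from that subspace, and decompose the resulting tensor of order $k-1$. Linear algebra then lifts this decomposition to order $k$.

Lifting by differentiation is due to Schmidt (1985) and Cohen and Moshkovitz (2023), and goes back to Flanders (1962) for spaces of matrices. Three further steps make it algorithmic. First, a nested convex program locates the subspace. Second, lattice reduction makes it rational. Third, under noise, we show that the algorithm behaves in distribution like a meromorphic function of its input, so that a small residual also has a small derivative.

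Section 2 describes the method, Section 3 states the results, Section 4 gives examples, and Section 5 concludes. The Supplement contains all proofs. We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $\|\cdot\|_2$ for the spectral norm, and $\langle\cdot,\cdot\rangle$ for the standard bilinear form. A standard Gaussian vector $w$ is complex and circular, with $\mathbb Eww^*=I$. "Plurisubharmonic" is abbreviated to psh. The order $k\ge2$ is fixed, and all polynomial bounds may depend on it.

## 2 Models and Methodology

### 2.1 Setting

Let $\mathcal T_l$ be the space of $l$-linear forms on $\mathbb C^n$, with $n\geq2$. Unequal dimensions are handled by padding with zeros. For $T\in\mathcal T_l$, write $T[x]=T(x,\cdot,\ldots,\cdot)$.

A *pattern* is a list $S_1,\ldots,S_R$ of nonempty proper subsets of $\{1,\ldots,l\}$. A *decomposition* with this pattern is a list $\theta=(u_q,v_q)_{q\le R}$, where $u_q$ is multilinear in the arguments indexed by $S_q$ and $v_q$ in the others. Its value is
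$$\mu(\theta)=\sum_{q=1}^Ru_qv_q.$$
For $l\ge2$, the partition rank $\mathrm{PR}(T)$ is the least $R$ such that $T=\mu(\theta)$ with complex factors. Always $\mathrm{PR}(T)\le n$. In order one, only the empty decomposition exists, and its value is zero.

### 2.2 Estimation

#### 2.2.1 Sequential Gaussian Scaling

For $g\in GL_n(\mathbb C)$ with singular values $\sigma_i$, let
$$D(g)=\sum_i(\sigma_i^2-1-\log\sigma_i^2),\qquad \Lambda(g)=\sum_i(\log\sigma_i^2)^2.$$
Define $\Psi_1(T)=\|T\|^2$ and, for $T\in\mathcal T_l$ with $l\ge2$,
$$f_T(g)=\mathbb E\,\Psi_{l-1}(T[gw])+D(g),\qquad \Psi_l(T)=\inf_gf_T(g).\tag{2.1}$$
A minimizer shrinks the directions that make $T[x]$ complicated, at a logarithmic cost for each direction. For $0\le\lambda\le1$ we also use
$$F_{T,\lambda}=f_T+\lambda\Lambda,\qquad \Psi_{l,\lambda}(T)=\inf_gF_{T,\lambda}(g).$$

#### 2.2.2 Lifting a Decomposition

The derivative of $\mu$ at $\theta$ is the linear map
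$$J_\theta\xi=\sum_q(\dot u_qv_q+u_q\dot v_q),\qquad \xi=(\dot u_q,\dot v_q)_{q\le R}.$$
Let $T\in\mathcal T_l$, and let $\theta$ have order $l-1$ and $R$ terms. Take a basis $y_1,\ldots,y_n$ of $\mathbb C^n$ with dual basis $\ell_1,\ldots,\ell_n$. Given $\xi_i=(\dot u_{qi},\dot v_{qi})_q$ for $i\le m$, put $e_i=T[y_i]-J_\theta\xi_i$. Since $T=\sum_i\ell_iT[y_i]$,
$$T=\sum_{i>m}\ell_iT[y_i]+\sum_q\Big(\sum_{i\le m}\ell_i\dot u_{qi}\Big)v_q+\sum_qu_q\Big(\sum_{i\le m}\ell_i\dot v_{qi}\Big)+\sum_{i\le m}\ell_ie_i.\tag{2.2}$$
The first three sums form the *lifted decomposition*, which has $n-m+2R$ terms. The last sum is its residual.

Both algorithms start from $T_1=T$. A forward pass selects a basis $Y_j=[y_1,\ldots,y_n]$ and a point $x_j$, and sets $T_{j+1}=T_j[x_j]$, for $j=1,\ldots,k-1$. A backward pass starts from the empty decomposition $\theta_k$ and lifts $\theta_{j+1}$ to $\theta_j$ by applying (2.2) to $T_j$.

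#### 2.2.3 Exact Data

Clear denominators, so that $T$ is integral. Let $\tau=1/(4^kn)$, and let $Q$ and $b$ be integers fixed in the proof of Theorem 1. Put
$$P_j=2^{2^{j-1}b},\qquad t_j=bP_j\cdots P_{k-1},\qquad t_k=b.$$

In forward step $j$, find a real rational $g_j$ that minimizes $f_{t_jT_j}$ to within $1$. Compute an LLL-reduced basis $Y_j$ of $\mathbb Z^n$ for the norm $\|g_j^{-1}y\|$. Call $y_i$ *short* if $\|g_j^{-1}y_i\|\le \tau P_j/(nQ)$, and list the $m_j$ short vectors first. Set $x_j=\sum_{i\le m_j}\alpha_iy_i$, with the $\alpha_i$ independent and uniform on $\{1,\ldots,Q\}$.

In backward step $j$, solve $J_{\theta_{j+1}}\xi_i=T_j[y_i]$ over $\mathbb Q$ for $i\le m_j$.

#### 2.2.4 Noisy Data

Here a target rank $r\ge1$ and a noise level $\delta>0$ are supplied. If $64kr\ge n$, return the $n$ coordinate slices. Otherwise put $m=n-64kr$, and divide $T$ by $K_0\delta$. The constants $K_0,\lambda,\varepsilon,\beta_j$ are fixed in Section A.2.3.

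In forward step $j$, minimize $F_{T_j,\lambda}$ to within $\varepsilon$, obtaining $g_j$. Draw independent standard Gaussians $w_0,\ldots,w_n$ and set
$$x_j=g_jw_0,\qquad Y_j=[g_jw_1,\ldots,g_jw_m,w_{m+1},\ldots,w_n].\tag{2.3}$$

In backward step $j$, form $L_j=[\beta_j^{-1}J_{\theta_{j+1}},\,I]$, which has full row rank. Draw a standard Gaussian matrix $\Omega_j$ of the shape of $L_j^*$, and set
$$\begin{pmatrix}\beta_j\xi_i\\ e_i\end{pmatrix}=\Omega_j(L_j\Omega_j)^{-1}T_j[y_i],\qquad i\le m.\tag{2.4}$$
Then $e_i=T_j[y_i]-J_{\theta_{j+1}}\xi_i$, as in (2.2). Finally, undo the initial rescaling.

Gaussian sketches such as (2.4) are standard (Halko et al., 2011). We use one in place of least squares because it is a rational function of the data and involves no complex conjugation.

## 3 Theoretical Properties

We consider two kinds of input.

**Assumption 1.** The tensor $T\in\mathcal T_k$ has rational entries written in binary. Time is measured in bit operations.

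**Assumption 2.** The tensor $T\in\mathcal T_k$ satisfies $\|T-T_*\|\le\delta$ for some unknown $T_*$ with $\mathrm{PR}(T_*)\le r$. Real arithmetic, comparisons, logarithms and Gaussian draws have unit cost.

The first two results show that (2.1) is controlled by the partition rank and can be minimized efficiently.

**Proposition 1.** (i) Each $\Psi_l$ is nonnegative, psh and zero at $0$. It is invariant under conjugation and under multiplication by scalars of modulus one. Moreover, $\sqrt{\Psi_l}$ is $1$-Lipschitz.

(ii) For $l\ge2$ and $t\ge1$,
$$0\le\Psi_l(tT)-\Psi_l(T)\le \mathrm{PR}(T)\log t^2,\qquad \Psi_l(T)\le1+\mathrm{PR}(T)\log_+\|T\|^2.$$

**Proposition 2.** Let $2\le l\le k$ and $\varepsilon,\eta\in(0,1)$. With probability at least $1-\eta$, one can find $g$ with $F_{T,\lambda}(g)\le\Psi_{l,\lambda}(T)+\varepsilon$, and a number within $2\varepsilon$ of $\Psi_{l,\lambda}(T)$. The number of operations is polynomial in $n$, $\log(2+\|T\|)$, $1/\varepsilon$ and $1/\eta$.

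If $\lambda=0$ and $T$ has entries in $\mathbb Q(\sqrt{-1})$, the bit complexity is polynomial in these quantities and the input length. If $T$ is also real, $g$ can be taken real and rational.

**Theorem 1.** Under Assumption 1, the algorithm of Section 2.2.3 runs in polynomial time and always returns a rational decomposition with $\mu(\theta)=T$. With probability at least $2/3$, it has at most $(2^{k-1}-1)\,\mathrm{PR}(T)$ terms.

**Remark 1.** The rank is not part of the input. The benchmark is the best *complex* decomposition, with no restriction on its coefficients. Thus a linear bound over $\mathbb Q$, whose existence follows from Baily and Lampert (2024), is attained in polynomial time. Keeping the shortest of several outputs makes the failure probability exponentially small.

**Theorem 2.** Under Assumption 2, let $s=n+\log(2+\|T\|/\delta)$. There is a polynomial $p_k$ such that the algorithm of Section 2.2.4 uses at most $p_k(s)$ operations and returns at most $k2^{k+5}r$ terms. With probability at least $2/3$,
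$$\|T-\mu(\theta)\|\le p_k(s)\,\delta.$$

**Remark 2.** (i) The noise may be adversarial, and the terms of $T_*$ may be arbitrarily large and nearly cancel. Such cancellation cannot be ignored, because tensors of bounded partition rank need not form a closed set (Baily and Danelon, 2026).

(ii) If $\delta$ is unknown, one can try $\delta=2^{-i}\|T\|$ down to the desired precision and keep the best fit. For real $T$, taking real parts gives a real decomposition with twice as many terms and no larger error.

The strength $\mathrm{str}(f)$ of a form $f$ is the least number of products of two complex forms of positive degree that sum to $f$. Let $\|f\|$ be the norm of its symmetric tensor, and put $\gamma_k=\binom{k}{\lfloor k/2\rfloor}$.

**Theorem 3.** Each of the following can be found in polynomial time with probability at least $2/3$.

(i) For a rational form $f$ of degree $k$: an expression of $f$ as a sum of at most $(2^{k-1}-1)\gamma_k\,\mathrm{str}(f)$ products of rational forms of positive degree.

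(ii) For a form $f$ of degree $k$ within $\delta$ of strength $r$: a sum of $O_k(r)$ such products, with complex factors, within $p_k(s)\delta$ of $f$. Time is measured as in Assumption 2.

(iii) For rational forms $f_1,\ldots,f_M$ of fixed degree $d\geq1$: at most $(2^d-1)\gamma_d\,r$ rational forms of positive degree whose ideal contains every $f_i$. Here $r$ is the least number of complex forms with this property.

**Remark 3.** For the edge monomials of a $d$-uniform hypergraph, Krull's height theorem shows that $r$ in (iii) is the vertex cover number. For $d\ge3$, this number is NP-hard to approximate within any constant below $d-1$ (Dinur et al., 2005). The factor in (iii) must therefore grow with $d$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

## 4 Illustrative Examples

The following examples are worked by hand. No simulations are reported.

**Example 1.** Let
$$T=\ell(z_1)G(z_2,z_3,z_4)+\langle z_1,z_2\rangle\langle z_3,z_4\rangle+\langle z_1,z_3\rangle\langle z_2,z_4\rangle,$$
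where $\ell\ne0$ is linear and $G$ is arbitrary. A generic $x_1\in\ker\ell$ removes $G$. A generic $x_2$ with $\langle x_1,x_2\rangle=0$ leaves $T_3=\langle x_1,z_3\rangle\langle x_2,z_4\rangle$. Any $x_3$ with $\langle x_1,x_3\rangle=0$ then gives $T_4=0$. Each subspace has codimension one, so the backward pass produces $1$, $3$ and finally $7$ terms, for every $n$.

**Example 2.** Let $T(x,y,z)=x_1y_1z_1+x_2\sum_iy_iz_i$, with subscripts denoting coordinates. At $x=(1,0,\ldots,0)$, the contraction is the single product $y_1z_1$. The range of $J_\theta$ consists of matrices of rank at most two, so lifting on the whole space fails for $n\ge3$. This is why the point $x_j$ is chosen at random.

## 5 Concluding Remarks

For every fixed order, partition rank decompositions within a constant factor of the shortest can be found in polynomial time, exactly over $\mathbb Q$ and stably under noise. The degrees of our polynomial bounds grow quickly with $k$, and we do not claim that the algorithms are practical. Three questions remain open here: the best factor in Theorem 1, whether $p_k(s)$ in the error bound can be replaced by a constant, and the corresponding problem over finite fields.

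---

# Supplement

## A.1 Decomposition Algorithm

1. Rescale the input as in Section 2.2.3 or 2.2.4, and call it $T_1$.
2. For $j=1,\ldots,k-1$, compute $g_j$ by Proposition 2, select $Y_j$ and $x_j$, and set $T_{j+1}=T_j[x_j]$.
3. Let $\theta_k$ be empty. For $j=k-1,\ldots,1$, compute the $\xi_i$ and form $\theta_j$ by (2.2).
4. Undo the rescaling and return $\theta_1$.

With exact data, return the $n$ coordinate slices if some linear system is inconsistent. With noisy data, return the empty decomposition if the time bound is exceeded.

## A.2 Proofs

Besides elementary properties of psh functions and the Schwartz–Zippel lemma, we use four known facts.

- **(F1)** A trigonometric matrix polynomial that is positive definite on the unit circle equals $hh^*$ there, for a matrix polynomial $h$ that is invertible on the closed disc (Rosenblatt, 1958).
- **(F2)** For an invertible rational $g$, the LLL algorithm finds in polynomial time a basis of $\mathbb Z^n$ with $\prod_i\|g^{-1}y_i\|\le2^{n^2}/|\det g|$ (Lenstra et al., 1982).
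- **(F3)** The components of a complex affine variety defined by $q$ equations of degree at most two have total degree at most $2^q$. The closure of a linear image of an irreducible variety of degree $\Delta$, if proper, lies in a hypersurface of degree at most $\Delta$ (Heintz, 1983).
- **(F4)** An $N\times N$ standard Gaussian matrix satisfies $\mathbb P(\sigma_{\min}\le t)\le Nt^2$ (Edelman, 1988).

Below, $C$ denotes an absolute constant that may change from line to line.

### A.2.1 The scaling problem

**Lemma 1.** The function $\Lambda$ is psh. For Hermitian $H$ and $A_t=e^{tH}g^*ge^{tH}$,
$$8\|H\|^2\le\frac{d^2}{dt^2}\Lambda(ge^{tH})\le8(1+\|\log A_t\|_2)\|H\|^2.$$

*Proof.* Order the $\sigma_i$ decreasingly. Then $\sqrt\Lambda/2$ is the maximum, over unit vectors with $a_1\ge\cdots\ge a_n$, of
$$\sum_ia_i\log\sigma_i=\sum_{i<n}(a_i-a_{i+1})\log\|\wedge^ig\|_2+a_n\log|\det g|.$$
Each of these functions is psh. Hence so are $\sqrt\Lambda$ and $\Lambda$.

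The first derivative in $t$ is $4\operatorname{tr}(H\log A_t)$. In an eigenbasis of $A_t$, with eigenvalues $e^{s_i}$, the second derivative is
$$4\sum_{i,j}|H_{ij}|^2(s_i-s_j)\coth\frac{s_i-s_j}2.$$
Now use $2\le x\coth(x/2)\le2+|x|$, with value $2$ at $x=0$. □

The next lemma combines the convexity of Kempf and Ness (1979) with a matrix form of the minimum principle of Kiselman (1978).

**Lemma 2.** Suppose that Proposition 1(i) holds in order $l-1$.

(a) $F_{T,\lambda}(g)$ is continuous and psh in $(T,g)$, depends on $g$ only through $gg^*$, and attains its infimum. For Hermitian $H$, it is convex along $t\mapsto ge^{tH}$.

(b) Replacing all singular values $\sigma>1$ of $g$ by $1$ lowers $F_{T,\lambda}$ by at least $\sum_{\sigma>1}(\sigma^2-1-\log\sigma^2)$.

(c) If $\lambda>0$, the minimizing covariance $\Sigma(T)=g_*g_*^*$ is unique, continuous in $T$, and at most $I$. Also,
$$F_{T,\lambda}(g_*e^H)\ge\Psi_{l,\lambda}(T)+4\lambda\|H\|^2.$$

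(d) Let $\lambda,\epsilon>0$, and let $M(\zeta)\in\mathcal T_l$ be holomorphic near a closed disc. There is a matrix polynomial $h$, invertible and with $\|h\|_2\le1$ on the disc, such that
$$F_{M(\zeta),\lambda}(h(\zeta))\le\Psi_{l,\lambda}(M(\zeta))+\epsilon$$
on the boundary. Consequently $\Psi_{l,\lambda}$ is continuous and psh.

*Proof.* (a) The map $(T,g)\mapsto T[gw]$ is holomorphic, and $0\le\Psi_{l-1}\le\|\cdot\|^2$. The functions $D(g)=\|g\|^2-n-\log|\det g|^2$ and $\Lambda$ are psh. This proves continuity and plurisubharmonicity.

All terms are unchanged under $g\mapsto gU$ with $U$ unitary. Thus $\zeta\mapsto F_{T,\lambda}(ge^{\zeta H})$ is subharmonic and independent of $\operatorname{Im}\zeta$, hence convex. Finally,
$$D(g)\le B\quad\Longrightarrow\quad|\log\sigma_i^2|\le B+1\ \text{ and }\ \|g\|^2\le2(B+n),\tag{A.1}$$
so sublevel sets are compact.

(b) Let $g_0$ be the truncated matrix. Then $gw$ has the law of $g_0w+g_1w'$ for some $g_1$ and an independent standard Gaussian $w'$. Averaging over the phase of $w'$ shows that dropping $g_1w'$ cannot increase the mean of a psh function. The term $\Lambda$ does not increase, and $D$ drops by the stated amount.

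(c) Every invertible matrix has the form $g_*e^HU$. The inequality and uniqueness follow from (a), applied with $\lambda=0$, and Lemma 1. Continuity follows from uniqueness and (A.1). Part (b) gives $\Sigma\preceq I$.

(d) On the boundary circle, the Fejér means of $\Sigma(M(\zeta))$ are positive definite, are at most $I$, and converge uniformly. Factor a sufficiently close one by (F1). The maximum principle gives $\|h\|_2\le1$ inside.

The function $F_{M(\zeta),\lambda}(h(\zeta))$ is subharmonic and dominates $\Psi_{l,\lambda}(M(\zeta))$. Hence the value of the latter at the centre is at most its boundary mean plus $\epsilon$. Let $\epsilon\to0$. Continuity follows from (c). □

**Proof of Proposition 1.** (i) The case $l=1$ is clear, and we use induction. As $\lambda\downarrow0$, the psh functions $\Psi_{l,\lambda}$ decrease to $\Psi_l$, which is therefore psh. The invariances and $\Psi_l(0)=0$ follow from (2.1).

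By Lemma 2(b), the infimum may be restricted to $\|g\|_2\le1$. For such $g$, Minkowski's inequality gives
$$f_{T+T'}(g)^{1/2}\le f_T(g)^{1/2}+(\mathbb E\|T'[gw]\|^2)^{1/2}\le f_T(g)^{1/2}+\|T'\|.$$
This proves the Lipschitz bound.

(ii) By (i), $u\mapsto\Psi_l(e^uT)$ is convex and nondecreasing. For the first assertion it therefore suffices to show that $\Psi_l(tT)\le(r+o(1))\log t^2$ as $t\to\infty$, where $r=\mathrm{PR}(T)$. The second assertion then follows because $\Psi_l\le1$ on the unit ball.

Take a decomposition with $r$ terms, of which $a$ have a factor that is a linear form in the first argument alone. Let $\Pi$ be the orthogonal projection onto the common kernel of these forms, and let $g=\Pi+t^{-1}(I-\Pi)$. Then $D(g)\le a\log t^2$ and
$$tT[gw]=tT[\Pi w]+T[(I-\Pi)w].$$
If $l=2$, then $a=r$ and $T[\Pi w]=0$. If $l\ge3$, then $\mathrm{PR}(T[\Pi w])\le r-a$. By induction and (i), in both cases
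$$\Psi_{l-1}(tT[gw])^{1/2}\le\{1+(r-a)\log_+(t^2\|T\|^2\|w\|^2)\}^{1/2}+\|T\|\|w\|.$$
Squaring and taking expectations gives $f_{tT}(g)\le(r+o(1))\log t^2$. □

**Proof of Proposition 2.** We use induction on $l$, noting that $\Psi_1$ is explicit. Write $F=F_{T,\lambda}$. Start at $g=2^{-q}I$, with $q\ge0$ the least integer such that $2^q\ge\|T\|$. There $F$ is at most
$$B=1+nq\log4+n(q\log4)^2.$$

Let $\mathcal E$ consist of the $2n^2$ Hermitian matrices $\pm E_{aa}$, $\pm(E_{ab}+E_{ba})$ and $\pm\sqrt{-1}(E_{ab}-E_{ba})$, where $E_{ab}$ are matrix units and $a<b$. Each step will move from $g$ to $ge^{tE}$ with $E\in\mathcal E$.

*Smoothness.* Suppose that $F(g)\le B$, $0\le t\le1$ and $g_t=ge^{tE}$. The variable $X_t=\Psi_{l-1}(T[g_tw])$ has a polynomially bounded second moment. For $l\ge3$, this follows from Proposition 1(ii) and (A.1). For $l=2$, it follows from $\mathbb EX_t^2\le2(\mathbb EX_t)^2\le2e^4B^2$.

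Differentiating the Gaussian density shows that $H\mapsto F(ge^H)$ is smooth, and that
$$\frac{d^2}{dt^2}\mathbb EX_t=4\,\mathbb E\big[X_t\{(w^*Ew-\operatorname{tr}E)^2-w^*E^2w\}\big].$$
This is at most $C(\mathbb EX_t^2)^{1/2}$. Together with Lemma 1 and (A.1), it gives a polynomial bound $L\ge1$ on $d^2F(g_t)/dt^2$.

*Progress.* Suppose also that $F(g)>\min F+\varepsilon$. By (A.1), there is a minimizer $ge^H$ with $\|H\|_2\le B+1$. Convexity makes the derivative in direction $H$ at most $-\varepsilon$.

The matrix $H$ is a nonnegative combination of members of $\mathcal E$ with total weight at most $n^2(B+1)$. So some $E$ has derivative at most $-\gamma$, where $\gamma=\varepsilon/\{n^2(B+1)\}$. A fixed step $t\in[\gamma/(2L),\gamma/L]$ in that direction lowers $F$ by at least $4\alpha$, where $\alpha=\gamma^2/(16L)$.

Estimate the current value and all $2n^2$ neighbouring values to within $\alpha/2$. Move if the estimated decrease is at least $2\alpha$, and stop if there is no such move. Each move lowers $F$ by at least $\alpha$. Thus at most $B/\alpha$ moves are needed, and the final point is within $\varepsilon$ of the minimum. We cap the number of moves accordingly.

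Each expectation is estimated by a sample mean of recursively estimated values of $\Psi_{l-1}$. By Chebyshev's inequality and a union bound, polynomially many samples suffice, with inverse-polynomial tolerances and failure probabilities in the recursive calls. The recursion has bounded depth.

*Bit complexity.* Choose $e^t$ rational. Since $E^3=E$, the matrix $e^{tE}=I+E\sinh t+E^2(\cosh t-1)$ has entries in $\mathbb Q(\sqrt{-1})$. The bit length of $g$ grows by a polynomial amount per move. The Lipschitz bound in Proposition 1(i) allows Gaussian samples to be rounded to polynomially many bits.

If $T$ is real and $\lambda>0$, uniqueness and conjugation invariance make $\Sigma(T)$ real. Letting $\lambda\downarrow0$ and using (A.1) gives a real minimizer for $\lambda=0$. The same descent then works with the real members of $\mathcal E$. □

### A.2.2 Exact data

Theorem 1 needs two more lemmas. The first turns a Gaussian average into a pointwise bound.

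**Lemma 3.** If $\psi\ge0$ is psh on $\mathbb C^n$ and invariant under scalars of modulus one, then $\psi(z)\le e^{\|z\|^2}\mathbb E\psi(w)$ for every $z$.

*Proof.* Write $z=\|z\|v$ with $\|v\|=1$, and decompose $w=\zeta v+w^\perp$. Averaging over the phase of $w^\perp$ gives $\mathbb E\psi(w)\ge\mathbb E\psi(\zeta v)$. The radial subharmonic function $\zeta\mapsto\psi(\zeta v)$ is nondecreasing in $|\zeta|$. Finally, $\mathbb P(|\zeta|\ge\|z\|)=e^{-\|z\|^2}$. □

The second says that, at a generic point, *every* decomposition lifts.

**Lemma 4.** Let $\mu:\mathbb C^p\to\mathbb C^N$ be quadratic with derivative $J_\theta$, and let $A:\mathbb C^m\to\mathbb C^N$ be linear. The set
$$\{\alpha:\ \mu(\theta)=A\alpha\text{ for some }\theta\text{ with }\operatorname{range}A\not\subseteq\operatorname{range}J_\theta\}$$
lies in the zero set of a nonzero polynomial of degree at most $m2^{N+p+1}$.

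*Proof.* For each column $A_i$ of $A$, consider the variety of triples $(\alpha,\theta,\nu)$ satisfying
$$\mu(\theta)=A\alpha,\qquad\nu^\top J_\theta=0,\qquad\nu^\top A_i=1.$$
These are $N+p+1$ equations of degree at most two. The projections of the $m$ varieties to the $\alpha$-space cover the set in question.

Any tangent vector satisfies $J_\theta\dot\theta=A\dot\alpha$, and hence $\nu^\top A\dot\alpha=0$. So $\dot\alpha$ is never the $i$th coordinate vector, and the projection is nowhere submersive. By generic smoothness, no component projects dominantly. Apply (F3). □

**Proof of Theorem 1.** Assume that $T\ne0$ is integral, and put $r=\mathrm{PR}(T)\le n$ and $c_j=n-m_j$. Run Proposition 2 with failure probability $1/(6k)$ in each step, and suppose that all calls succeed.

*Step 1: solvability.* Every decomposition in the backward pass has at most $2^kn$ terms. There are $2^{\mathrm{poly}(n)}$ such patterns, each with $N,p\le\mathrm{poly}(n)$. Condition on everything before $x_j$ is drawn, and apply Lemma 4 to $A\alpha=\sum_{i\le m_j}\alpha_iT_j[y_i]$.

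By the Schwartz–Zippel lemma, some $Q=2^{\mathrm{poly}(n)}$, independent of $b$, has the following property. With probability at least $5/6$, for every $j$ and every decomposition $\theta$ of $T_{j+1}$ with at most $2^kn$ terms, all the systems $J_\theta\xi_i=T_j[y_i]$ are solvable. For rational $\theta$, they are then solvable over $\mathbb Q$.

On this event, if $T_k=0$, the backward pass succeeds and returns $\sum_j2^{j-1}c_j$ terms. It remains to show that $T_k=0$ and to bound this sum.

*Step 2: the potential.* Let $V_j=\Psi_{k-j+1}(t_jT_j)$. The vector $z=(P_jg_j)^{-1}x_j$ has norm at most $\tau$, and $t_{j+1}T_{j+1}=t_jT_j[g_jz]$. By Lemma 3,
$$V_{j+1}\le e^{\tau^2}\{V_j+1-D(g_j)\}.$$
Iterating, and using $D\ge0$, gives
$$V_k+\sum_jD(g_j)\le e^{k\tau^2}(V_1+k).\tag{A.2}$$
Proposition 1(ii) gives
$$V_1\le1+(2^{k-1}-1)\,rb\log4+n\log(b^2\|T\|^2).\tag{A.3}$$

*Step 3: the long vectors.* Lemma 2(b) gives $\|g_j\|_2\le2$, so $\|g_j^{-1}y_i\|\ge1/2$ for all $i$. By (F2),
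$$2^{-n}\Big(\frac{\tau P_j}{nQ}\Big)^{c_j}\le\frac{2^{n^2}}{|\det g_j|}.$$
Since $-\log|\det g_j|^2\le D(g_j)+n$, we obtain
$$2^{j-1}c_j\,b\log4\le D(g_j)+K_1,\tag{A.4}$$
where $K_1\le\mathrm{poly}(n)$ does not depend on $b$.

*Step 4: the choice of $b$.* Our choice of $\tau$ gives $(e^{k\tau^2}-1)2^{k-1}r\le1/4$. Let $b$ be a sufficiently large polynomial in $n+\lceil\log\|T\|\rceil$. Then (A.2)–(A.4) yield
$$\frac{V_k}{b\log4}+\sum_j2^{j-1}c_j<(2^{k-1}-1)r+1.$$
The sum is an integer, so it is at most $(2^{k-1}-1)r$. For $b>2^kn\log4$, we also get $b^2\|T_k\|^2=V_k<b^2$. As $T_k$ is integral, it vanishes.

The total failure probability is at most $1/3$. All numbers have polynomial bit length, because there are boundedly many rounds of minimization, lattice reduction and linear algebra. Whenever the systems at level one are solved, (2.2) has zero residual. The output is therefore always an exact decomposition. □

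### A.2.3 Noisy data

The degree in Lemma 4 is exponential, so that lemma does not give a polynomial error bound. We replace it by an analytic argument. In this section, "poly" denotes a quantity bounded by a polynomial in $s$.

Put $K_0=6n\sqrt{1+2ns}$. After rescaling, $\|T\|\le e^s$ and $\|T-T_*\|\le1/K_0$. Set
$$\eta=\frac1{100k^2n},\qquad K=\frac{n+1}{\sqrt\eta},\qquad A=e^s(4K)^k,\qquad B=1+2n\log A,$$
$$\varepsilon_1=\frac1{8kn^2},\qquad\lambda=\frac{\varepsilon_1}{2n(B+1)^2},\qquad\varepsilon=\frac{c_0\lambda\eta^2}{n},$$
where $c_0\in(0,1)$ is a small absolute constant. Each forward step calls Proposition 2 with tolerances $\varepsilon$ and $\eta$.

If $M$ has order $l\ge2$ and $\|M\|\le A$, then $\Psi_l(M)\le B$. By (A.1), a minimizer of $f_M$ has $\Lambda\le n(B+1)^2$. Hence $\Psi_{l,\lambda}(M)\le\Psi_l(M)+\varepsilon_1/2$, and a successful call returns $g$ with
$$f_M(g)\le\Psi_l(M)+\varepsilon_1.\tag{A.5}$$

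With $t^2=1+1/n$, define, for $M$ of any order $l$,
$$\rho(M)=n\{\Psi_l(M)-\Psi_l(M/t)\}\ge0.$$
Proposition 1(ii) gives $\rho(T_*)\le r$ and $\Psi_k(T)\le1+2ns$. By the Lipschitz bound, replacing $T$ by $T_*$ changes each of the two potentials by at most $3\sqrt{1+2ns}/K_0=1/(2n)$. Thus
$$\rho(T)\le r+1.\tag{A.6}$$

**Lemma 5.** If (A.5) holds, then $\|g\|_2^2\le1+1/n$ and $\mathbb E\rho(M[gw])\le\rho(M)+n\varepsilon_1$. Moreover, at most $2\rho(M)+4$ singular values of $g$ are below $2^{-1/2}$.

*Proof.* The first claim follows from Lemma 2(b), since $x-1-\log x\ge1/(4n^2)>\varepsilon_1$ for $x\ge1+1/n$. For the second, subtract $f_{M/t}(g)\ge\Psi_l(M/t)$ from (A.5). For the third,
$$\Psi_l(M/t)\le f_{M/t}(tg)=f_M(g)+\|g\|^2/n-n\log(1+1/n).$$
Using $n^2\log(1+1/n)\ge n-1/2$, we get $\sum_i(1-\sigma_i^2)\le\rho(M)+1$. The negative summands total at least $-1$, and each small singular value contributes more than $1/2$. □

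The next estimate is a simple form of Nevanlinna's lemma on the logarithmic derivative. For a disc $\mathbb D$, let $\frac12\mathbb D$ be the concentric disc of half the radius.

**Lemma 6.** Let $G=\mathcal P/\mathcal Q$, where the vector $\mathcal P$ and the scalar $\mathcal Q$ are holomorphic and bounded by $e^W$, $W\ge1$, on a disc $\mathbb D$ of radius $\varrho$. Outside a fraction $\eta$ of $\frac12\mathbb D$,
$$|\mathcal Q|\ge e^{-W}\quad\Longrightarrow\quad\|G'\|\le\frac{CW}{\varrho\sqrt\eta}(1+\|G\|).$$

*Proof.* For holomorphic $H$ and $u=\log(1+\|H\|^2)$,
$$\tfrac12\partial\bar\partial(1+u)^2\ge\partial\bar\partial u+|\partial u|^2=\frac{\|H'\|^2}{1+\|H\|^2}.$$
Take $H=e^W\mathcal P$ or $H=e^W\mathcal Q$, and integrate against a smooth cutoff. The right side then has mean at most $CW^2/\varrho^2$ on $\frac12\mathbb D$.

By Markov's inequality, outside a fraction $\eta$ we have $\|\mathcal P'\|\le K'(e^{-W}+\|\mathcal P\|)$ and the same bound for $\mathcal Q$, with $K'=CW/(\varrho\sqrt\eta)$. The quotient rule completes the proof. □

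The following lemma is the main step. It replaces the forward pass by a holomorphic map.

**Lemma 7.** There is $\kappa\ge1/\mathrm{poly}$ with the following property. Let $M(\zeta)\in\mathcal T_l$, $1\le l\le k$, be holomorphic near a closed disc $\mathbb D$, with $K^{l-1}\|M\|\le A$ on $\mathbb D$. Let $\zeta$ be uniform on $\frac12\mathbb D$. Let $Z$ list the vectors (2.3) generated by the $l-1$ forward steps started at $M(\zeta)$. For every measurable $\varphi$ with values in $[0,1]$,
$$\mathbb E\varphi(\zeta,Z)\le5(l-1)\eta+\sup\ \operatorname*{avg}_{\zeta\in\frac12\mathbb D'}\varphi(\zeta,Z(\zeta)).$$
The supremum is over discs $\mathbb D'\subseteq\mathbb D$ whose radius is $\kappa^{l-1}$ times that of $\mathbb D$, and over holomorphic maps $Z(\cdot)$ on $\mathbb D'$ whose vectors have norm at most $K$.

*Proof.* The case $l=1$ is trivial. Let $l\ge2$, take $\mathbb D$ to be the unit disc, and let $\kappa\le1/8$. The function $v(\zeta)=\Psi_{l,\lambda}(M(\zeta))$ is subharmonic and lies in $[0,B+1]$.

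Let $\Delta(a)\ge0$ be the mean of $v$ on the circle $|\zeta-a|=\kappa$, minus $v(a)$. Fix a smooth $\chi\ge0$ that equals one on $\frac12\mathbb D$ and is supported in $\frac34\mathbb D$. Its circular means differ from it by at most $C\kappa^2$. Moving the averaging from $v$ to $\chi$ in $\int\chi\Delta$ gives
$$\operatorname*{avg}_{a\in\frac12\mathbb D}\Delta(a)\le CB\kappa^2.\tag{A.7}$$

Draw $a$ uniformly from $\frac12\mathbb D$, and then draw $\zeta$ uniformly from $\frac12\mathbb D_a$, where $\mathbb D_a$ has centre $a$ and radius $\kappa$. This changes the law of $\zeta$ by at most $C\kappa$ in total variation.

Fix $a$, and take $h$ from Lemma 2(d) on $\mathbb D_a$ with tolerance $\kappa^2$. Both $u(\zeta)=F_{M(\zeta),\lambda}(h(\zeta))$ and $v$ are subharmonic, and $u\ge v$. On $\frac12\mathbb D_a$, the mean of $u$ is at most its mean on $\partial\mathbb D_a$, and the mean of $v$ is at least $v(a)$. Therefore
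$$\mathbb E(u-v\mid a)\le\Delta(a)+\kappa^2.\tag{A.8}$$

By Pinsker's inequality, the laws of $n+1$ independent copies of $g_*e^Hw$ and of $g_*w$ differ by at most $C\sqrt n\|H\|$ in total variation. Apply this and Lemma 2(c) both to the computed matrix $g$ and to $h(\zeta)$. Given $\zeta$, replacing $g$ by $h(\zeta)$ in (2.3) changes the law by at most
$$\eta+C\sqrt{n\varepsilon/\lambda}+C\sqrt{n\{u(\zeta)-v(\zeta)\}/\lambda}.$$
The middle term is at most $\eta$ by the choice of $c_0$. By (A.7) and (A.8), the last term contributes at most $C\kappa\sqrt{nB/\lambda}$ on average. Choose $\kappa\ge1/\mathrm{poly}$ so that this quantity and $C\kappa$ are both at most $\eta$.

At a further cost $\eta$, restrict to $\|[w_0,\ldots,w_n]\|\le K$. The total cost is at most $5\eta$.

Now fix $a$ and the $w_i$. The vectors of the first step are holomorphic on $\mathbb D_a$, with norm at most $K$, and $\zeta$ is still uniform on $\frac12\mathbb D_a$. The remaining steps start at the holomorphic family $M(\zeta)[h(\zeta)w_0]$ of order $l-1$. Apply the induction hypothesis on $\mathbb D_a$. □

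**Proof of Theorem 2.** The output has at most $(2^{k-1}-1)64kr\le k2^{k+5}r$ terms. Write $\mathcal R_j=T_j-\mu(\theta_j)$. We show that $\|\mathcal R_1\|\le\mathrm{poly}$ with probability at least $2/3$.

*Step 1: a good event.* Call a forward step regular if its minimization succeeds and $\|[w_0,\ldots,w_n]\|\le K$. All steps are regular except with probability at most $2k\eta$. As long as they are regular, $\|T_j\|\le e^s(2K)^{j-1}\le A$, so (A.5) applies.

By (A.6) and Lemma 5, the expectation of $\rho(T_j)$, restricted to regular earlier steps, is at most $r+2\le3r$. Outside a further probability $1/10$, therefore, $\rho(T_j)\le30kr$ for all $j\le k$. In order one, $\rho(M)=n\|M\|^2/(n+1)$, so
$$\|\mathcal R_k\|^2=\|T_k\|^2\le60kr.\tag{A.9}$$
Also, each $g_j$ has at least $m$ singular values of size at least $2^{-1/2}$.

Project the first $m$ columns of $Y_j$ onto the leading $m$ left singular vectors of $g_j$. By (F4), these columns have least singular value at least $1/\mathrm{poly}$, except with probability $\eta$. The other columns, projected onto the orthogonal complement of the first $m$, form a square standard Gaussian matrix. Block triangular inversion gives $\|Y_j^{-1}\|\le\mathrm{poly}$, except with probability $2\eta$.

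Next write $L_j=(L_jL_j^*)^{1/2}U_j$. The rows of $U_j$ are orthonormal, and $L_jL_j^*\succeq I$. Given $L_j$, the square matrix $U_j\Omega_j$ is standard Gaussian. By (F4), except with probability $2\eta$,
$$\|\Omega_j\|\le\mathrm{poly},\qquad|\det L_j\Omega_j|\ge e^{-\mathrm{poly}},\qquad\|\Omega_j(L_j\Omega_j)^{-1}L_j\|_2\le\mathrm{poly}.\tag{A.10}$$
The last matrix equals $\Omega_j(U_j\Omega_j)^{-1}U_j$, so these bounds do not depend on the $\beta_j$.

Let $\mathcal G$ be the event that all bounds in this step hold. Then $\mathbb P(\mathcal G^c)\le1/10+6k\eta$.

*Step 2: rational formulas.* We claim that $\theta_j=\mathcal P_j/\mathcal Q_j$, where $\mathcal P_j$ and $\mathcal Q_j$ are polynomials in $T_j$ and $(x_i,Y_i,\Omega_i)_{i\ge j}$. Their degrees are at most poly, their absolute coefficient sums are at most $e^{\mathrm{poly}}$, and $|\mathcal Q_j|\ge e^{-\mathrm{poly}}$ on $\mathcal G$.

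Take $\mathcal Q_k=1$, and suppose that the claim holds for $j+1$. Then $\|\theta_{j+1}\|\le e^{\mathrm{poly}}$ on $\mathcal G$. Fix a deterministic $\beta_j\ge e^{-\mathrm{poly}}$ such that
$$\beta_j(1+\|\theta_{j+1}\|)\le1\quad\text{on }\mathcal G.\tag{A.11}$$
This choice involves only the constants already fixed at later levels.

Since $J_\theta$ is linear in $\theta$, the matrix $\mathcal Q_{j+1}L_j$ is polynomial. Cramer's rule in (2.2) and (2.4) proves the claim with
$$\mathcal Q_j=\mathcal Q_{j+1}\det(Y_j)\det(\mathcal Q_{j+1}L_j\Omega_j).$$
The lower bound on $|\mathcal Q_j|$ follows from Step 1.

*Step 3: approximate solvability.* Fix $j<k$ and $i\le m$. We show that on $\mathcal G$, outside an event of probability $(5k+4)\eta$, some $\xi$ satisfies
$$\|\xi\|\le\mathrm{poly}\cdot(1+\|\theta_{j+1}\|),\qquad\|T_j[y_i]-J_{\theta_{j+1}}\xi\|\le\mathrm{poly}\cdot(1+\|\mathcal R_{j+1}\|).\tag{A.12}$$

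Condition on the earlier steps, on $g_j$, and on $w_1,\ldots,w_n$ of step $j$. We may assume that these satisfy the regularity bounds. Replace $w_0$ by $w_0+\zeta(\eta/K)w_i$, with $\zeta$ independent and uniform on $|\zeta|\le1/2$. This changes its law by at most $\eta$. At a further cost $\eta$, fix $w_0$ with $\|w_0\|\le K$. The next tensor is now
$$M(\zeta)=T_j[g_jw_0]+\zeta(\eta/K)T_j[y_i],$$
which satisfies the hypothesis of Lemma 7 on the unit disc.

Let $\varphi(\zeta,Z)$ be the probability, over $\Omega_{j+1},\ldots,\Omega_{k-1}$, that the following three things all occur: these matrices obey the norm bound in (A.10), $\mathcal Q_{j+1}$ obeys the lower bound of Step 2, and (A.12) has no solution.

Take any holomorphic $Z(\cdot)$ allowed in Lemma 7, and fix sketch matrices that obey the norm bound. By Step 2,
$$\theta_{j+1}=\frac{\mathcal P_{j+1}}{\mathcal Q_{j+1}},\qquad \mathcal R_{j+1}=\frac{\mathcal Q_{j+1}^2M-\mu(\mathcal P_{j+1})}{\mathcal Q_{j+1}^2}$$
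are quotients of holomorphic functions bounded by $e^{\mathrm{poly}}$, on a disc of radius at least $1/\mathrm{poly}$. Apply Lemma 6 to both. Outside a fraction $2\eta$ of the half-radius disc, wherever the lower bound on $\mathcal Q_{j+1}$ holds,
$$\|\theta_{j+1}'\|\le\mathrm{poly}\cdot(1+\|\theta_{j+1}\|),\qquad\|\mathcal R_{j+1}'\|\le\mathrm{poly}\cdot(1+\|\mathcal R_{j+1}\|).$$

Differentiating $M=\mu(\theta_{j+1})+\mathcal R_{j+1}$ gives
$$(\eta/K)\,T_j[y_i]=J_{\theta_{j+1}}\theta_{j+1}'+\mathcal R_{j+1}'.$$
So $\xi=(K/\eta)\theta_{j+1}'$ satisfies (A.12) at these points. The supremum in Lemma 7 is therefore at most $2\eta$, and $\mathbb E\varphi\le(5k+2)\eta$. Adding the two costs above proves the assertion.

*Step 4: propagation.* By a union bound, $\mathcal G$ and all instances of (A.12) hold except with probability at most
$$1/10+6k\eta+nk(5k+4)\eta<1/3.$$
On this event, (A.11) and (A.12) show that $L_jz=T_j[y_i]$ has a solution of norm at most $\mathrm{poly}\cdot(1+\|\mathcal R_{j+1}\|)$. By (A.10), the solution (2.4) obeys a bound of the same form.

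By (2.2), $\mathcal R_j=\sum_{i\le m}\ell_ie_i$, and $\|Y_j^{-1}\|\le\mathrm{poly}$. Hence
$$\|\mathcal R_j\|\le\mathrm{poly}\cdot(1+\|\mathcal R_{j+1}\|).$$
Starting from (A.9) and iterating $k-1$ times gives $\|\mathcal R_1\|\le\mathrm{poly}$. Undoing the rescaling multiplies the error by $K_0\delta$. On $\mathcal G$, Proposition 2 bounds the running time by a polynomial in $s$. □

**Proof of Theorem 3.** The symmetric tensor of a product of forms of degrees $a$ and $k-a$ is a sum of $\binom ka$ multilinear products. So a form of strength $r$ has a symmetric tensor of partition rank at most $\gamma_kr$. Apply Theorem 1 or 2 and set all arguments equal. Symmetrization does not increase the norm, which gives (i) and (ii).

For (iii), let $\tilde f_i$ be the symmetric tensor of $f_i$, and put
$$T(z_1,\ldots,z_d,y)=\sum_iy_i\tilde f_i(z_1,\ldots,z_d).$$
If $f_i=\sum_{q\le r}g_qh_{iq}$ for all $i$, the same expansion gives $\mathrm{PR}(T)\le\gamma_dr$. Apply Theorem 1 in order $d+1$. From each product, keep the factor that does not involve $y$, and set its arguments equal. Comparing coefficients of $y_i$ shows that the resulting forms generate an ideal containing every $f_i$. □
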